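\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper, margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\FM}{\operatorname{FM}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\title{Meanders of genus proportional to the number of crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
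A meander of genus $g$ is a pair of transverse simple closed curves on a closed oriented surface of genus $g$. Delecroix, Goujard, Zograf and Zorich counted meanders with a given number of bigons when the genus is fixed and the number of crossings tends to infinity. We let the genus grow together with the number of crossings.

We prove an asymptotic formula, with a power-saving error term, for the number of filling meanders of genus $g$ with $n$ bigons and exactly $N$ crossings. It is uniform for $n\le g^c$ and for all $N\le g^{1+c}$, where $c>0$ is an absolute constant. In particular, the number of mapping class group orbits of ordered filling pairs of curves with intersection number $N$ is asymptotic to $C\cdot R^N\cdot N^{2g-9/2}$ when $g/N$ stays in a compact subset of $(0,\frac12)$, with $C$ and $R$ explicit functions of the ratio. We also find the probability that a random arc system of large genus closes up to a meander.

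Equidistribution in moduli spaces is not available in this regime. We replace it by a bound for characters of symmetric groups, a sieve for short closed curves, and surgeries which split and merge long ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Higher genus meanders}
A \emph{meander of genus $g$} is an ordered pair $(\alpha,\beta)$ of transversally intersecting simple closed curves on a closed oriented surface of genus $g$, taken up to orientation preserving diffeomorphisms. On the sphere, the number of meanders with $N$ crossings is expected to behave as $const\cdot R^N\cdot N^\gamma$ for even $N$, see~\cite{LZ}. This conjecture is open.

V.~Delecroix, \'E.~Goujard, P.~Zograf and A.~Zorich~\cite{DGZZ1}, \cite{DGZZ2} discovered that meanders with a given number $n$ of bigons can be counted. The dual of a meander is a square-tiled surface with one horizontal and one vertical band of squares. By equidistribution in the moduli space of quadratic differentials, these two conditions become independent as $N\to\infty$. It follows that there are about $C_{g,n}N^{6g-6+2n}$ meanders with at most $2N$ crossings, where $C_{g,n}$ is expressed through a Masur--Veech volume. Using the work of A.~Aggarwal~\cite{Ag}, they also found the behavior of $C_{g,n}$ as $g\to\infty$. The order of the two limits is essential there, since equidistribution is applied in each genus separately.

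\subsection{Meanders of growing genus}
A meander is \emph{filling} if it cuts the surface into discs. There are then $N+2-2g$ discs, so $N\ge 2g-1$. When $N$ is comparable to $g$, the number of squares is comparable to the dimension of the moduli space. Square-tiled surfaces are too sparse to equidistribute, and the principal stratum no longer dominates the count.

Earlier work at this end of the range concerns the extreme value $N=2g-1$. Bounds for that case were given by T.~Aougab and S.~Huang~\cite{AH} and by T.~Aougab, W.~Menasco and M.~Nieland~\cite{AMN}. S.~Mondal~\cite{Mo} counted the corresponding curve systems with no restriction on components or self-intersections. For maps without curves, the regime of genus proportional to size has been studied more thoroughly. T.~Budzinski and B.~Louf~\cite{BL} counted triangulations up to a subexponential factor, and precise asymptotics for unicellular maps are derived from a recursion in~\cite{EFLW}. No such recursion is known for meanders.

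In this paper we count filling meanders for every value of the ratio $g/N$, and up to $N=g^{1+c}$. The answer is a sum over strata of quadratic differentials in which each stratum enters through its dimension. The term of the principal stratum reproduces the large genus formula of~\cite{DGZZ2}. We do not treat $N>g^{1+c}$, nor a number of bigons proportional to $N$, and our method says nothing about the classical problem.

\subsection{Technique of the proofs}
A pair of multicurves is encoded by three involutions. The condition that $\alpha$ is connected can be handled by characters of the symmetric group, and so can the condition that $\beta$ is connected. The difficulty is that the Frobenius formula cannot impose both at once. We fix a connected $\alpha$ and treat $\beta$ in three steps.

First, we show that the local structure of a random surface does not depend on the global arrangement of one of its two multicurves (Proposition~\ref{pr:local}). The use of characters for random surfaces goes back to A.~Gamburd~\cite{Ga}, see also~\cite{CP}. The mixing theorem of L.~Teyssier and P.~Th\'evenin~\cite{TT} requires the proportion of $2$-cycles to tend to zero, while for us it may tend to one. We need instead a bound for the character ratios which appear in the work of A.~Eskin and A.~Okounkov~\cite{EO} on pillowcase covers. Marked points are handled with Gelfand--Tsetlin bases, an idea used for random covers by M.~Magee and D.~Puder~\cite{MP}.

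Second, we compute by a sieve the probability that $\beta$ has no short components. Here we exclude ``tangles'' in the manner of J.~Friedman~\cite{Fr}.

Third, we use surgeries on $\beta$ which preserve $\alpha$, the genus and the number of bigons, and which split or merge components. Locality, now applied with the roles of the multicurves exchanged, shows that the possible surgeries are evenly spread along $\beta$. Double counting then compares the absence of short components with connectedness. This step is inspired by the switching method~\cite{MW} and by the split-merge characterization of the Poisson--Dirichlet law~\cite{DMZZ}.

\subsection{Structure of the paper}
Section~\ref{s:results} states the results, and Section~\ref{s:dict} translates them into the language of permutations. The three steps above occupy Sections~\ref{s:local}, \ref{s:short} and~\ref{s:long}. The proofs are completed in Section~\ref{s:proofs}.

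\section{Filling meanders and arc systems}\label{s:results}

\subsection{Count of meanders}
Denote by $\FM_{g,n}(N)$ the number of filling meanders of genus $g$ with exactly $n$ bigons and exactly $N$ crossings. By the bigon criterion, $\FM_{g,0}(N)$ is the number of mapping class group orbits of ordered filling pairs of simple closed curves with geometric intersection number $N$.

The \emph{profile} of a filling pair of multicurves is the partition $\nu=(1^{m_1}2^{m_2}\dots)$ of $2N$, where $m_j$ is the number of faces with $2j$ sides. Let $\cP=\cP_{g,n}(N)$ be the set of partitions of $2N$ with $F=N+2-2g$ parts and with $m_1=n$. Put
\[
z_\nu=\prod_j j^{m_j}m_j!\,,\qquad d_\nu=N-m_2=2g-2+\sum_{j\ne2}m_j\,.
\]
Thus $d_\nu$ is the dimension of the stratum of quadratic differentials with $m_j$ singularities of order $j-2$ for each $j\neq2$.

\begin{Theorem}\label{th:main}
Let $c=10^{-5}$. As $g\to\infty$, uniformly for $0\le n\le g^c$ and $2g-1+n\le N\le g^{1+c}$,
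\begin{equation}\label{eq:main}
\FM_{g,n}(N)=2^{N-1}(N-1)!\sum_{\nu\in\cP}\frac1{z_\nu\, d_\nu}\cdot\big(1+O(g^{-c})\big)\,.
\end{equation}
\end{Theorem}

We made no attempt to optimize $c$. In the proportional regime the sum can be evaluated. Let $\varphi=F/N$, define $x\in(0,1)$ by
\[
\varphi=\frac{2(1-x)}{x^2}\,\Phi(x),\quad \Phi(x)=-\log(1-x)-x\,,
\qquad\text{and put}\qquad
v=\frac2\varphi\left(\frac{2-x}{1-x}-\frac2\varphi\right).
\]

\begin{Corollary}\label{cor:linear}
If $N\to\infty$ and $g/N$ stays in a compact subset of $(0,\frac12)$, then
\[
\FM_{g,0}(N)\sim\frac{1}{2x\varphi\sqrt{2\pi v}}\cdot R^N\cdot N^{2g-\frac92}\,,
\qquad\text{where}\quad
R=\frac{2e^{\varphi-1}}{x^2}\left(\frac{x^2}{2(1-x)}\right)^{\varphi}.
\]
\end{Corollary}

\subsection{Probability of getting a meander from an arc system}
Consider the filling pairs $(\alpha,\beta)$ of genus $g$ with $n$ bigons and $N$ crossings in which $\alpha$ is a simple closed curve and $\beta$ is a multicurve. Cutting along $\alpha$ turns such a pair into an arc system together with an identification of its two boundary components. Let $\operatorname P_{g,n}(N)$ be the proportion of meanders among these pairs.

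\begin{Theorem}\label{th:arc}
Under the assumptions of Theorem~\ref{th:main},
\[
\operatorname P_{g,n}(N)=\frac{\sqrt\pi}{2}\cdot
\frac{\sum_{\nu\in\cP}z_\nu^{-1}d_\nu^{-1}}{\sum_{\nu\in\cP}z_\nu^{-1}d_\nu^{-1/2}}\cdot\big(1+O(g^{-c})\big)\,.
\]
Under the assumptions of Corollary~\ref{cor:linear}, $\operatorname P_{g,0}(N)\sim\frac12\sqrt{\pi/(xN)}$.
\end{Theorem}

The three statements are proved in Section~\ref{s:proofs}.

\begin{Remark}
Fix $g$ and $n$, put $d=6g-6+2n$, and let $N\to\infty$ in the main term of~\eqref{eq:main}. The principal stratum dominates and contributes $(2N)^{d-1}/\big(3^{4g-4+n}(4g-4+n)!\,n!\,d\big)$. Summing up to $2N$ crossings gives
\[
\frac1d\left(\frac83\right)^{4g-4}\left(\frac{16}3\right)^{n}\frac{N^d}{(4g-4+n)!\,n!\,2d}\,,
\]
which agrees with the large genus asymptotics of $C_{g,n}$ in~\cite{DGZZ2}. Similarly, $xN\sim6g$ when $g/N$ is small, and $\frac12\sqrt{\pi/(6g)}$ is the probability found there. This suggests the following statement.
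\end{Remark}

\begin{Conjecture}
For fixed $n$, the two sides of~\eqref{eq:main} are equivalent as $g\to\infty$ uniformly in all $N\ge2g-1+n$.
\end{Conjecture}

\section{Dictionary of involutions}\label{s:dict}

Let $(\alpha,\beta)$ be a filling transverse pair of multicurves with $N$ crossings. A \emph{dart} is a germ of $\beta$ at a crossing, and an \emph{arc} is an edge of $\beta$. Let $D$ be the set of the $2N$ darts, and let $\cI$ be the set of fixed-point-free involutions of $D$. Label each germ of $\alpha$ by the dart which precedes it counterclockwise. The pair is determined by three elements of $\cI$: the involution $\iota$ exchanges the two darts at a crossing, $a$ exchanges the ends of each edge of $\alpha$, and $b$ exchanges the ends of each arc. Composing from right to left, put
\[
\phi=\iota a\,,\qquad\psi=\iota b\,,\qquad\sigma=\iota ab=\phi\cdot b=\psi\cdot bab\,.
\]
The $j$-cycles of $\sigma$ are the faces with $2j$ sides. A component of $\beta$ of \emph{length} $k$, that is, with $k$ crossings, gives two $k$-cycles of $\psi$ exchanged by $b$. We call them its \emph{sides}. The faces along a side $C$ are the cycles of $\sigma$ containing the darts $bx$, $x\in C$. In the same way $\phi$ describes $\alpha$. For a permutation $\tau$, the \emph{$\tau$-distance} from $x$ to $y$ is the least $|i|$ with $\tau^ix=y$, and is infinite if there is none.

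Fix $\iota$, and let $\cC\subset\cI$ consist of those $b$ for which $\iota b$ has two cycles. Then $|\cC|=2^{N-1}(N-1)!$, and the centralizer of $\iota$ is transitive on $\cC$. Fix $a\in\cC$, so that $\alpha$ is connected and $\phi$ has two $N$-cycles.

Let $\Sigma$ be the set of permutations with cycle type in $\cP$. For an even permutation $\tau$ put
\[
\Omega_\nu(\tau)=\{b\in\cI:\ \tau b\text{ has type }\nu\}\,,\qquad\Omega(\tau)=\{b\in\cI:\ \tau b\in\Sigma\}\,,\qquad\Omega=\Omega(\phi)\,.
\]
We write $\PP_{\tau,\nu},\EE_{\tau,\nu}$ and $\PP_\tau,\EE_\tau$ for probability and expectation when $b$ is uniform in these sets and $\sigma=\tau b$. The permutations commuting with $\iota$ and $a$ form a dihedral group $\mathrm{Dih}$ of order $2N$. Its orbits in $\Omega$ are the pairs considered in Theorem~\ref{th:arc}, and its orbits in $\Omega\cap\cC$ are the meanders counted by $\FM_{g,n}(N)$.

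From now on we make the assumptions of Theorem~\ref{th:main}, and $N$ is large. We set
\[
\Lambda=N^{1/1000},\quad K=\lceil\Lambda^5\rceil,\quad L=K^3,\quad\ell=3KL,\quad\epsilon=N^{-1/10000},\quad H=\sum_{k\le K}\frac1{2k}\,.
\]
Note that $n$ and $N/g$ are at most $\Lambda^{1/100}$. For $\nu\in\cP$ let $q=m_2/N$, so that $1-q=d_\nu/N\ge g/N$. A component of $\beta$ is \emph{short} if its length is at most $K$, and $\cV\subset\cI$ is the set of $b$ without short components. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$.

\section{Characters and locality}\label{s:local}

\subsection{Two character bounds}
Let $\chi^\lambda$ be the irreducible character indexed by $\lambda$, and $f^\lambda$ its degree. The \emph{level} of $\lambda\vdash2N$ is $k=2N-\max(\lambda_1,\lambda_1')$. We refer to~\cite{JK} for the Murnaghan--Nakayama rule and for $2$-quotients. Put $\Delta(\mu)=|\mu|!/\prod_i a_i!\,b_i!$, where $(a_i\,|\,b_i)$ are the Frobenius coordinates of $\mu$. The hook formula gives $f^\mu\le\Delta(\mu)$. We use the following results.
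\begin{itemize}
\item (S.~Fomin and N.~Lulov~\cite{FL}.) One has $\chi^\lambda(\cI)^2=O(\sqrt N f^\lambda)$.
\item (M.~Larsen and A.~Shalev~\cite[Theorems 1.1 and 2.2]{LS}.) Uniformly as $|\mu|\to\infty$, one has $\Delta(\mu)\le|\mu|\,(f^\mu)^{1+o(1)}$, and $|\chi^\mu(\tau)|\le(f^\mu)^{1/3+o(1)}$ if all cycles of $\tau$ have length at least $3$.
\end{itemize}

\begin{Lemma}\label{lm:char}
Let $\lambda\vdash2N$ have level $k$, and let $\chi^\lambda(\cI)\ne0$. If $\tau$ has $m\le g$ fixed points and $N-d$ cycles of length $2$, where $d\ge g$, then
\[
|\chi^\lambda(\tau)|\le N^{O(\sqrt k+m+1)}\,e^{-kd/(12N)}\,|\chi^\lambda(\cI)|\,.
\]
\end{Lemma}
\begin{proof}
Let $t(\kappa)$ be the number of standard domino tableaux of shape $\kappa$. Then $|\chi^\lambda(\cI)|=t(\lambda)$, and these tableaux correspond to the standard fillings of the $2$-quotient $(\lambda^0,\lambda^1)$ by $1,\dots,N$. Let $\tau'\in S_{2d}$ be $\tau$ with its $2$-cycles deleted. The Murnaghan--Nakayama rule gives
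\begin{equation}\label{eq:domino}
\frac{|\chi^\lambda(\tau)|}{t(\lambda)}\le\EE\,\frac{|\chi^\kappa(\tau')|}{t(\kappa)}\,,
\end{equation}
where $\kappa$ is formed by the first $d$ dominoes of a uniformly random domino tableau of shape $\lambda$.

Let $s\le\sqrt k+1$ be the size of the Durfee square of $\lambda$. Let $\xi_i$ be the positive numbers among $\kappa_j-j+\frac12$ and $\kappa_j'-j+\frac12$. There are at most $2s$ of them, and their sum is $2d$. The analogous numbers for $\kappa^0$ and $\kappa^1$ together have the form $\xi_i/2\pm1/4$. Put $\cH=\prod_i(2d/\xi_i)^{\xi_i}$. By Stirling's formula and the first Larsen--Shalev bound,
\[
f^\kappa\le N^{O(s)}\cH\,,\qquad t(\kappa)=\binom d{|\kappa^0|}f^{\kappa^0}f^{\kappa^1}\ge N^{-O(s)}\cH^{0.45}.
\]
Removing the fixed points first and using the second bound, we get $|\chi^\kappa(\tau')|\le(2N)^m(f^\kappa)^{0.35}$. Moreover, $\cH\ge\exp(2d-\max\xi_i)$. Call the first rows and first columns of the two quotient diagrams \emph{lines}. The ratio on the right of~\eqref{eq:domino} is therefore at most $N^{O(s+m)}\sum e^{-Y/5}$. Here the sum is over the four lines, and $Y$ is the number of entries $1,\dots,d$ outside the line.

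Consider a line of length $l$, with hook lengths $h_1,\dots,h_l$. Then $N-l\ge(k-1)/2$. By the hook formula, a given $l$-subset of $\{1,\dots,N\}$ fills this line with probability at most $\binom Nl^{-1}\prod_j h_j/l!$. Since $h_j\le l-j+s$ for $j>s$, we have $\prod_jh_j/l!\le N^s\binom{l+s}s$. So, up to a factor $N^{O(s)}$, we may assume that the subset is uniform. Hoeffding's comparison of sampling with and without replacement~\cite{Ho} then gives $\EE e^{-Y/5}\le\exp(-0.18\,d(N-l)/N)\le2e^{-kd/(12N)}$.
\end{proof}

\begin{Lemma}\label{lm:long}
If $\lambda$ has level $k$ and $\tau$ has at most $t$ cycles of length at most $M$, then $|\chi^\lambda(\tau)|\le N^{O(k/M+t+1)}$.
\end{Lemma}
\begin{proof}
We may assume that $\lambda_1=2N-k$. Remove rim hooks in a fixed order of lengths, and call a hook special if it is not contained in the first row. Once a special hook meeting the first row is removed, at most $k$ boxes remain in that row. Hence all special hooks but one have total size at most $2k$, and there are at most $2k/M+t+1$ special hooks. A rim hook tableau is determined by the steps at which they occur and by their top rows.
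\end{proof}

\subsection{Locality}

\begin{Proposition}\label{pr:local}
Let $\nu\in\cP$.

\textup{(i)} If $\tau$ is even and all its cycles are longer than $\Lambda$, then
\begin{equation}\label{eq:onesided}
|\Omega_\nu(\tau)|=\frac{2\,(2N-1)!!}{z_\nu\sqrt{1-q}}\,\big(1+O(N^{-0.4})\big)\,.
\end{equation}

\textup{(ii)} Let $(r+n+1)^2(N/g)^2\log^4N\le M\le N^{1/10}$. Let $\tau,\tau'$ be even, with all cycles longer than $M$. Let $\mathbf x,\mathbf x'$ be $r$-tuples of darts, called \emph{marks}, such that $\tau^ex_i=x_j\iff\tau'^ex'_i=x'_j$ whenever $|e|\le M$. If $f(\sigma,\mathbf x)$ is invariant under relabeling of $D$ and $|f|\le1$, then
\[
\EE_{\tau,\nu}f(\sigma,\mathbf x)-\EE_{\tau',\nu}f(\sigma,\mathbf x')=O\big(e^{-Mg/(20N)}\big)\,.
\]
The same holds for $\EE_\tau$ and $\EE_{\tau'}$.
\end{Proposition}

The last error remains negligible after multiplication by $N^{O(r+1)}$, and we omit it in applications.

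\begin{proof}
After relabeling, we may assume that $\mathbf x=\mathbf x'$ consists of the last $r$ elements of $D=\{1,\dots,2N\}$. Let $h$ be uniform in their pointwise stabilizer $S_{2N-r}$. Expanding the indicator function of $\cI$ in characters, we obtain
\begin{equation}\label{eq:T}
|\Omega_\nu(\tau)|\,\EE_{\tau,\nu}f=\frac{|\cI|}{(2N)!}\sum_{\sigma\text{ of type }\nu}f(\sigma,\mathbf x)\,T(\tau,\sigma),\qquad
T(\tau,\sigma)=\sum_\lambda\chi^\lambda(\cI)\,\EE_h\chi^\lambda(\tau^{-1}h\sigma h^{-1}).
\end{equation}

\emph{Terms of level at most $M$ are the same for $\tau$ and $\tau'$.}
Conjugate partitions contribute equally, since $\tau$ is even and $F\equiv N\pmod 2$. So let $\lambda_1\ge2N-M$. By the Jacobi--Trudi formula, $\chi^\lambda(\pi)$ is a linear combination of the functions
\begin{equation}\label{eq:tuples}
\#\{(y_1,\dots,y_j)\text{ distinct}:\ \pi y_i=y_{u(i)}\text{ for all }i\}\,,\qquad j\le M,\ u\in S_j\,.
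\end{equation}
For $\pi=\tau^{-1}h\sigma h^{-1}$, the probability that a given tuple is counted depends only on the equalities which hold among the $y_i$, the $\tau y_i$ and the marks. By inclusion-exclusion, it suffices to show that every system of such equalities has equally many solutions for $\tau$ and for $\tau'$. The system splits into connected subsystems, each of which expresses its unknowns as $\tau^ey$ for a single $y$. The remaining conditions either have the form $\tau^ey=y$, or tie $y$ to marks, and all exponents involved differ by at most $M$. By our hypotheses the number of solutions, which is $0$, $1$ or $2N$, is the same for $\tau$ and $\tau'$.

\emph{Terms of level $k>M$ are small.}
Let $\rho$ be the representation $\lambda$. In the Gelfand--Tsetlin basis~\cite{OV}, the commutant of $S_{2N-r}$ has a basis of matrix units $E_{UV}$. Here $U,V$ are standard tableaux of a common skew shape $\lambda/\mu$ with $r$ boxes. Averaging over $h$ is the orthogonal projection onto this commutant, so
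\begin{equation}\label{eq:units}
\EE_h\chi^\lambda(\tau^{-1}h\sigma h^{-1})=\sum_{\mu}\frac1{f^\mu}\sum_{U,V}\tr\big(\rho(\tau^{-1})E_{UV}\big)\,\tr\big(\rho(\sigma)E_{VU}\big)\,.
\end{equation}
The sum has at most $(2N)^{2r}$ terms, and $f^\mu\ge(2N)^{-r}f^\lambda$.

Every subdiagram of $\lambda$ has $O(\sqrt k)$ corners. By Lagrange interpolation at their contents, $E_{VV}$ is a product of $O(r\sqrt k)$ factors $(X_i-c')/(c''-c')$, where the $X_i$ are Jucys--Murphy elements and $c'\ne c''$ are integers. By Young's orthogonal form, $E_{UV}$ is obtained from $E_{VV}$ by multiplying by at most $r^2$ factors $(s_i-1/\delta)/\sqrt{1-\delta^{-2}}$. Here $s_i$ is a transposition of marks and $|\delta|\ge2$. Since $r\le\sqrt k$, it follows that $E_{UV}$ is a linear combination of operators $\rho(\pi)$, with coefficients of total size $N^{O(r\sqrt k)}$, in which each $\pi$ is a product of $t=O(r\sqrt k)=o(g)$ transpositions.

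The permutation $\tau^{-1}\pi$ has at most $2t$ cycles of length at most $M$. The permutation $\sigma\pi$ has at most $n+2t$ fixed points and at most $N-g$ cycles of length $2$. Apply Lemma~\ref{lm:long} and Lemma~\ref{lm:char} to the two traces in~\eqref{eq:units}, and then the Fomin--Lulov bound. The term of $\lambda$ in $T$ is at most
\[
N^{O((r+n+1)\sqrt k+k/M)}\,e^{-kg/(12N)}.
\]
There are $e^{O(\sqrt k)}$ partitions of level $k$. By the lower bound on $M$, all terms with $k>M$ together contribute $O(e^{-Mg/(20N)})$.

\emph{The main term.}
Take $r=0$ and $M=\Lambda$. Then the terms of $T$ are $\chi^\lambda(\cI)\chi^\lambda(\tau)\chi^\lambda(\sigma)/f^\lambda$. By~\eqref{eq:tuples}, for $\lambda_1\ge2N-M$ the value $\chi^\lambda(\tau)$ is the same as for a $2N$-cycle. So only the hooks $(2N-k,1^k)$ remain. Their characters $\chi_k$ satisfy $\chi_k(\tau)=(-1)^k$, $\chi_k(\cI)=(-1)^{\lceil k/2\rceil}\binom{N-1}{\lfloor k/2\rfloor}$, and
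\[
\sum_k\chi_k(\sigma)(-t)^k=(1-t^2)^{m_2}B(t),\qquad B(t)=\sum_iB_it^i=(1-t)^{n-1}\prod_{j\ge3}(1-t^j)^{m_j}.
\]
The coefficient $B_0=1$ contributes to $T/2$ the sum
\[
\sum_{j\le M/2}\binom{m_2}j\binom{N-1}j\Big/\binom{2N-1}{2j}=\sum_{j\le M/2}\binom{2j}j4^{-j}\big(q^j+O(M^2/N)\big)=(1-q)^{-1/2}+O(M^3/N)\,.
\]
For $i\ge1$ and $k=2j+i\le M$, the coefficient $B_i$ contributes at most
\[
|B_i|\binom Nj\binom{N-1}{\lfloor k/2\rfloor}\Big/\binom{2N-1}k\le2|B_i|\,(M/\sqrt N)^i.
\]
At $t=M/\sqrt N$ we have $\sum_i|B_i|t^i\le(1+t)^n(1-t)^{-1}(1+t^3)^N=1+O(M^3/\sqrt N)$. Thus $T=2(1-q)^{-1/2}+O(M^4/\sqrt N)$, which proves (i).

In particular, the average of $T$ over $\sigma$ of type $\nu$ is at least $1$ in the setting of (ii). Dividing~\eqref{eq:T} by its value for $f=1$ proves (ii). Summing over $\nu$ before dividing gives the statement for $\EE_\tau$.
\end{proof}

\subsection{Rare coincidences}
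Two arcs $\{x,bx\}$ and $\{\phi^ix,b\phi^ix\}$ are \emph{parallel} if $b\phi^ix=\phi^{-i}bx$. This holds for $i=1$ when $bx$ lies in a $2$-cycle of $\sigma$. We call a dart $x$ \emph{defective} if, for some $|i|,|j|\le\ell$, one of the following holds:
\begin{enumerate}
\item[(a)] $bx=\phi^jx$;
\item[(b)] $b\phi^ix=\phi^jbx$ with $i+j\ne0$;
\item[(c)] $b\phi^ix=\phi^{-i}bx$ with $i>0$, and $bx$ is not in a $2$-cycle of $\sigma$.
\end{enumerate}

\begin{Lemma}\label{lm:rare}
The following holds under $\PP_{\phi,\nu}$, uniformly in $\nu\in\cP$.
\begin{enumerate}
\item[(i)] Outside an event of negligible probability, the proportion of defective darts is at most $N^{-0.8}$.
\item[(ii)] Let $\mu_\sigma$ be a symmetric measure of mass at most $1$ on pairs of distinct darts, depending equivariantly on $\sigma$, whose marginals give mass $O(\Lambda/N)$ to each dart. Outside an event of negligible probability, the pairs at $\phi$-distance at most $\Lambda$ have mass at most $N^{-0.8}$.
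\item[(iii)] The event $T_0$ that, for some $x$, all of $\phi x,\dots,\phi^Lx$ lie in $2$-cycles of $\sigma$ has probability at most $e^{-K}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Fix $\sigma$ of type $\nu$, take $b$ uniform in $\cI$, and put $\tau=\sigma b$. By~\eqref{eq:onesided}, $\tau$ has two $N$-cycles with probability at least $1/(2N^2)$. Conditioning on this event gives $\PP_{\phi,\nu}$ up to relabeling. So, at the cost of a factor $2N^2$, we may work with a uniform $b$ and read $\tau$ for $\phi$.

Given $x$, reveal $b$ step by step along the four walks $y\mapsto\sigma^{\pm1}by$ started at $x$ and at $bx$, for $\ell+1$ steps each. These walks consist of the darts $\tau^ix$, $b\tau^{-i}bx$, $\tau^ibx$ and $b\tau^{-i}x$. The exploration \emph{fails}, and is stopped, if $x$ or a newly revealed value of $b$ is a fixed point of $\sigma$ or lies within $\sigma$-distance $2$ of a dart met earlier. If it does not fail, all arcs met are distinct, with two exceptions: the walks share their first arc, and the two walks with a common start coincide as long as they meet only $2$-cycles. In that case $x$ is not defective.

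Fix $j$ and explore successively from $j$ independent uniform darts. Given the past, each exploration fails with probability $O_j(\ell(\ell+n)/N)\le N^{-0.9}$. So the $j$-th moment of the proportion of defective darts under $\PP_{\phi,\nu}$ is at most $2N^{2-0.9j}$. Markov's inequality with $j$ large gives (i).

For (ii), draw the starting pairs $(x,y)$ from $\mu_\sigma$, count $y$ as met, and follow the single walk $\tau^ix$. Unless this exploration fails, $y\ne\tau^ix$ for $1\le i\le\Lambda$. The same moment bound applies.

For (iii), follow the walk $\tau^ix$. While it meets only $2$-cycles, each step reveals a new value of $b$, unless the cycle of $\tau$ closes, which the conditioning excludes. The new value lies in a $2$-cycle with probability at most $q+O(L/N)\le1-g/(2N)$. Finally, $4N^3(1-g/(2N))^L\le e^{-K}$.
\end{proof}

\section{Short components}\label{s:short}

In this section $\nu\in\cP$ is fixed, probabilities refer to $\PP_{\phi,\nu}$, and distances between crossings are measured along $\alpha$.

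\begin{Proposition}\label{pr:short}
One has $\PP(b\in\cV)=e^{-H}(1-q)^{-1/2}\big(1+O(N^{-0.1})\big)$.
\end{Proposition}

\subsection{Patterns}
The darts at an interval of consecutive crossings of $\alpha$ form two $\phi$-intervals, which we call its \emph{halves}. A \emph{pattern} consists of $s$ intervals of length at most $\ell$, at mutual distances greater than $L$, and of $O(K\log^2N)$ prescribed arcs with ends in these intervals, such that every half contains an end. It may include conditions on which ends lie in $2$-cycles of $\sigma$.

The condition $bx=y$ means that $\sigma x=\phi y$. Apply Proposition~\ref{pr:local}(ii) with $M=L/2$, marking the ends and their images under $\phi$. It shows that the probability of a pattern does not change when its $2s$ halves are moved, \emph{independently of each other}, to any positions at mutual $\phi$-distances greater than $L$. Averaging over these placements gives
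\begin{equation}\label{eq:calibrate}
\PP(\text{pattern})=\frac{1+O(s^2\ell/N)}{(2N)^{2s}}\cdot\EE\,\#\{\text{placements which occur in }b\}\,.
\end{equation}

The \emph{graph} of a pattern has the halves as vertices and the arcs as edges. A connected component of the graph is \emph{plain} if it is one edge with distinct ends. It is \emph{bad} if it has at least three vertices or forces one of its darts to be defective.

\begin{Lemma}\label{lm:pattern}
If all but $O(1)$ components are plain and some component is bad, then the pattern has probability $O\big((2N)^{-s}N^{-0.3}\big)$.
\end{Lemma}
\begin{proof}
Given $b$, the placement of a component is determined by the position of one dart. So there are at most $2N$ placements of it, and at most $2N\cdot N^{-0.8}$ if it forces a defect, outside the event excluded in Lemma~\ref{lm:rare}(i). By~\eqref{eq:calibrate}, the probability is $O((2N)^{-s}N^{-w})$, where $w$ is a sum over components. A component with $u$ vertices contributes $u/2-1$ to $w$, and $0.8$ more if it forces a defect. A component with one vertex contains a loop, so it forces a defect of type (a). Hence all contributions are nonnegative, and a bad component contributes at least $0.3$.
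\end{proof}

\subsection{The sieve}
A side of a component of $\beta$ is \emph{singular} if it borders a face which is not a quadrangle. Group together the components which bound annuli tiled by quadrangles. The resulting classes are the maximal vertical \emph{cylinders} of the dual square-tiled surface, and each has exactly two singular sides.

A family of components is \emph{$M$-sparse} if its crossings, listed with multiplicity, are at mutual distances greater than $M$. Let $G_r$ (respectively $G'_r$) be $2^{-r}$ times the number of $r$-element sets of short singular sides whose components form an $L$-sparse (respectively $\ell$-sparse) family. Put $r_0=\lfloor\log^2N\rfloor$ and $\omega=\sum_{k\le K}(1-q^k)/(2k)$.

\begin{Lemma}\label{lm:moments}
For $r\le r_0$, both $\EE G_r$ and $\EE G'_r$ equal $\omega^r/r!+O(N^{-0.7}H^r/r!)$.
\end{Lemma}
\begin{proof}
Fix lengths $k_1,\dots,k_r\le K$ with sum $k$. A sparse ordered family of rooted sides is described by darts $x_{ij}$, $j\in\mathbb Z/k_i$, with $bx_{ij}=\iota x_{i,j+1}$. There are $(2N)^k(1+O(k^2\ell/N))$ choices of these darts. Together with the requirement that each side is singular, each choice is a pattern with $s=k$.

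The placements in~\eqref{eq:calibrate} which occur are the tuples of darts $(y_{ij})$ such that all $y_{ij}$ and $by_{ij}$ are at mutual $\phi$-distances greater than $L$, and for every $i$ some $by_{ij}$ is not in a $2$-cycle. Independent uniform darts satisfy the second condition with probability $\prod_i(1-q^{k_i})$. By Lemma~\ref{lm:rare}(i), they violate the first with probability $O(k^2L/N+kN^{-0.8})$. So the expected number of ordered rooted families is $\prod_i(1-q^{k_i})+O(N^{-0.7})$. Divide by $r!\prod_i2k_i$ and sum over the lengths.
\end{proof}

A \emph{tangle} is either a short component which is not $L$-sparse, or two short components in different cylinders which have crossings at distance at most $L$. Let $T$ be the event that there is a tangle.

\begin{Lemma}\label{lm:tangle}
One has $\sum_{0\le r\le r_0}\EE[G'_r\,1_T]=O(N^{-0.15})$.
\end{Lemma}
\begin{proof}
Suppose that $\beta$ contains an $\ell$-sparse family $\Gamma_0$ of $r$ short components and a tangle $\Gamma_1$. Group the crossings of $\Gamma_0\cup\Gamma_1$ into \emph{clusters} by linking those at distance at most $L$. Since $\Gamma_1$ has at most $2K$ crossings, each cluster contains at most one crossing of $\Gamma_0$ and has length at most $\ell$.

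If some cluster meets both $\Gamma_0$ and $\Gamma_1$, let $C$ be the component of $\Gamma_0$ passing through it. Otherwise follow a component of $\Gamma_1$ until it first returns to a cluster, and let $C$ be the part between the two visits to that cluster. We extend $\Gamma_0\cup C$ to a pattern with a bad component. Below, to \emph{follow} an arc means to continue along $\beta$ until reaching a cluster which has already been visited.

\emph{Case 1: the path $C$ begins and ends in the same half.} The component of this half contains a loop or has at least three vertices. Follow the arc which continues $C$ out of the opposite half, so that this half also contains an end.

In the remaining cases every half of every cluster of $C$ contains exactly one end of an arc of $C$.

\emph{Case 2: some arc of $\Gamma_1$ with an end in one of these halves is not parallel to the arc of $C$ there.} Follow it. The component of that half has at least three vertices, or forces a defect of type (a) or (b).

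\emph{Case 3: all such arcs are parallel.} Then each arc of $C$ translates the crossings of one cluster into the next cluster. Going once around $C$, we get a translation of a finite set into itself, which must be trivial. So $C$ closes up, and the components of $\Gamma_1$ are parallel to $C$ and visit each of its clusters once. In particular they are $L$-sparse. Hence $\Gamma_1$ consists of two components in different cylinders, with sides $C_1$ and $\phi^iC_1$, where $0<i\le\ell$.

Let $j\ge0$ be least such that $\phi^jC_1$ is a singular side; then $j<i$. Choose $x\in\phi^jC_1$ with $bx$ not in a $2$-cycle. Add the arcs at $x$ and at $\phi^{i-j}x$, together with this condition on $bx$. They force a defect of type (c).

In each case we get a pattern to which Lemma~\ref{lm:pattern} applies. Its intervals are spanned by its crossings in the visited clusters. We count these patterns. Each of the $s$ intervals is created by a free choice of one dart, in at most $2N$ ways. There are at most two path lengths to choose, each at most $K$. At most five path ends are attached to intervals already created, each in $O(r_0K\ell)$ ways. The weights $1/(r!\prod_i2k_i)$ of the families $\Gamma_0$ sum to at most $e^H$. The total is therefore $O\big(e^HK^2(r_0K\ell)^5N^{-0.3}\big)=O(N^{-0.15})$.
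\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:short}]
Let $X$ be the number of short cylinders. Outside $T\cup T_0$, the two singular sides of a short cylinder pass within distance $L$ of each other, while short singular sides in distinct cylinders form an $L$-sparse family. Hence $G_r=\binom Xr$ there. The Bonferroni inequalities give
\[
\Big|\PP(X=0)-\sum_{r<r_0}(-1)^r\EE G_r\Big|\le\EE G_{r_0}+2\sum_{r\le r_0}\EE[G_r1_{T\cup T_0}]\,.
\]
We have $G_r1_T\le G'_r1_T+(G_r-G'_r)$ and $G_r\le(2N)^{r}$. By Lemmas~\ref{lm:rare}(iii), \ref{lm:moments} and~\ref{lm:tangle}, it follows that $\PP(X=0)=e^{-\omega}+O(N^{-0.15})$. Finally, $\omega=H+\frac12\log(1-q)$ up to a negligible error, and $e^{H}=O(\sqrt K)$.
\end{proof}

\section{Long components}\label{s:long}

\begin{Proposition}\label{pr:descent}
One has $\displaystyle|\Omega\cap\cC|=\frac{\sqrt\pi\,e^H}{2\sqrt N}\,|\Omega\cap\cV|\,\big(1+O(\epsilon\log N)\big)$.
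\end{Proposition}

\subsection{Surgeries and their weights}
For a permutation $\pi$, let $\deg\pi$ be the number of transpositions $t$ with $\pi t\in\Sigma$. We call $\pi$ \emph{regular} if $\deg\pi\ge N/\Lambda$ and no dart is moved by more than $(\Lambda/N)\deg\pi$ of these transpositions. Let $\overline W(\sigma)$ be the proportion of transpositions $t$ for which $\sigma t$ is regular.

\begin{Lemma}\label{lm:regular}
For all but a negligible proportion of $\sigma\in\Sigma$, one has $\overline W(\sigma)=1-O(1/\Lambda)$.
\end{Lemma}
\begin{proof}
The nontrivial cycles of $\sigma$ number $F'=F-n$ and have total length $N'=2N-n$. Let $\nu_{\max}$ be the largest length, and put $Q(\sigma)=\sum_{j\ge4}m_j\,j(j-3)/2$. We first show that, with negligible exceptions,
\begin{equation}\label{eq:typical}
\nu_{\max}\le2\Lambda^{1/4}N/F'\qquad\text{and}\qquad Q(\sigma)\ge2N\nu_{\max}/\Lambda\,.
\end{equation}

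The first inequality is trivial if $F'\le\Lambda^{1/4}$, so assume the opposite. List the nontrivial cycles by decreasing least element, and let $p_1<\dots<p_{F'}=N'$ be the partial sums of their lengths. The probability of such a sequence is proportional to $\prod_i1/p_i$. Fix an interval $I\subset[2,N'-2]$ of $\lceil\Lambda^{1/4}N/F'\rceil$ integers, and let $P_j$ be the probability that $I$ contains exactly $j$ of the $p_i$.

Move a point $p_i\notin I$, with $i<F'$, to a position $p\in I$ at distance at least $2$ from all the points. This multiplies the probability by $p_i/p$. Double counting gives
\[
P_j\,(F'-1-j)(|I|-3j-2)\le P_{j+1}\,(j+1)\sum_{u\le2N}\frac{2N}u\,.
\]
So $P_j/P_{j+1}=O_j(\Lambda^{-1/4}\log N)$ for each fixed $j$, and $P_0$ is negligible. A union bound over $I$ proves the first inequality.

If $F'\le N/4$, then $Q\ge\frac12N'(N'/F'-3)\ge N^2/F'$ by convexity, and the second inequality follows. If $F'>N/4$, it suffices to have $Q\ge N\Lambda^{-1/2}$. When this fails, $m_4\le N\Lambda^{-1/2}$, and $m_3\ge3g$ because $\sum_{j\ge3}(j-2)m_j=4g-4+n$. Replace two parts $3,3$ of $\nu$ by $2,4$, and repeat this $\lfloor\sqrt N\rfloor$ times. Each step stays in $\cP$ and multiplies the size of the conjugacy class by $\frac{9m_3(m_3-1)}{8(m_2+1)(m_4+1)}\ge2$. So these profiles have negligible total weight.

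Now assume~\eqref{eq:typical} and put $\pi=\sigma t$. Discard the proportion $O((n+1)/N)$ of transpositions which create or destroy a fixed point. If $t$ merges two cycles, then $\deg\pi=Q(\pi)\ge Q(\sigma)$, and each dart is moved by at most $2\nu_{\max}$ of the transpositions counted. So $\pi$ is regular.

If $t$ splits a cycle, then $\deg\pi$ counts the pairs of darts in different nontrivial cycles of $\pi$. Hence $\deg\pi\ge\frac12N'(N'-\pi_{\max})$, where $\pi_{\max}$ is the largest cycle length, and $\pi$ is regular unless $\pi_{\max}>N'-3N/\Lambda$. In the latter case $t$ either moves a dart outside the longest cycle of $\sigma$, or cuts from that cycle a piece shorter than $3N/\Lambda$. These transpositions form a proportion $O(1/\Lambda)$.
\end{proof}

By~\eqref{eq:onesided}, the exceptional set also has negligible probability under $\PP_\tau$ whenever all cycles of $\tau$ are longer than $\Lambda$. For $\sigma\in\Sigma$ and transpositions $t_1,t_2$, put
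\[
W(\sigma;t_1,t_2)=\begin{cases}\binom{2N}2\big/\deg(\sigma t_1)&\text{if $\sigma t_1$ is regular and }\sigma t_1t_2\in\Sigma\,,\\0&\text{otherwise.}\end{cases}
\]
The mean of $W$ over $t_2$ is $0$ or $1$, and its mean over $(t_1,t_2)$ is $\overline W(\sigma)$. Regularity gives
\begin{equation}\label{eq:W}
W\le2\Lambda N\,,\qquad\frac1{2N-1}\sum_{y'\neq x'}W\big(\sigma;t_1,(x'\,y')\big)\le\Lambda\quad\text{for all }t_1\text{ and }x'.
\end{equation}

Let $e=\{x,y\}$ be a pair of darts on different arcs. The \emph{surgery} at $e$ replaces $b$ by $b^e=(x\,y)\,b\,(x\,y)$. It multiplies both $\sigma$ and $\psi$ on the right by $(x\,y)(bx\ by)$, and it does not affect $\iota$ or $a$. If $x$ and $y$ lie on different components of $\beta$, these components merge. If $y=\psi^jx$, their component splits into two, one of them of length $j$. For $b\in\Omega$ put
\[
w_b(e)=W\big(\sigma;(x\,y),(bx\ by)\big)\,,\qquad e^*=\{bx,by\}\,.
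\]
The map $(b,e)\mapsto(b^e,e^*)$ is an involution. The weight $w_b(e)$ vanishes unless $b^e\in\Omega$. The reverse surgery passes through the same intermediate permutation $\sigma\cdot(x\,y)$, so
\begin{equation}\label{eq:reversible}
w_{b^e}(e^*)=w_b(e)\qquad\text{whenever }b,b^e\in\Omega\,.
\end{equation}

\subsection{Surgeries are evenly spread}
In this subsection $b\in\cV$ is fixed, and $a$ is uniform among all elements of $\cI$ with $\iota ab\in\Sigma$. Then $\sigma=\psi\cdot bab$ has law $\PP_\psi$. We call two darts \emph{far} if their $\psi$-distance exceeds $\Lambda$.

\begin{Lemma}\label{lm:spread}
Let $\rho(e)\ge0$ be weights, not depending on $a$, supported on pairs $e=\{x,y\}$ with $x,y,bx,by$ mutually far. Assume that $\rho=O(1/(KN))$. Put $U=\sum_e\rho(e)$ and $S=\sum_e\rho(e)w_b(e)$. Then
\[
\EE_\psi\big(|S-U|-\epsilon(U+1)\big)_+=O\big(N^{-0.6}(U+1)\big)\,.
\]
\end{Lemma}
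\begin{proof}
Let $p=700$, and expand $\EE_\psi(S-\overline WU)^p$ as a sum over tuples $(e_1,\dots,e_p)$ of the terms
\[
\prod_i\rho(e_i)\cdot\EE_\psi\prod_i\big(w_b(e_i)-\overline W\big)\,.
\]
The expectation involves $\sigma$ and the $4p$ marks in $\bigcup_i(e_i\cup e_i^*)$. The cycles of $\psi$ are much longer than $p\Lambda$. By Proposition~\ref{pr:local}(ii) with $M=\Lambda$, we may compute the expectation under $\PP_\phi$, with the marks placed anywhere provided that the relative positions up to distance $\Lambda$ are kept. In particular, marks which are far from all the others may be averaged over their admissible positions, and these positions form a proportion $1-O(\Lambda/N)$ of all. Note that $x$ is far from a $b$-invariant set if and only if $bx$ is.

We first bound $\EE\prod_i(w_b(e_i)+1)$ by averaging out $e_p,e_{p-1},\dots$ in turn. Call $e_i$ \emph{new} if both its darts are far from the marks of $e_1,\dots,e_{i-1}$. A new pair contributes a factor $O(1)$. By~\eqref{eq:W}, a pair with exactly one far dart contributes $O(\Lambda)$, and a pair with none contributes $O(\Lambda N)$. Only $O(\Lambda)$ darts are not far from the earlier marks. So, after summation with the weights $\rho$, the new pairs contribute $O(U)$ and the other pairs contribute
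\[
O\Big(\frac{\Lambda N\cdot\Lambda+\Lambda^2\cdot\Lambda N}{KN}\Big)=O(\Lambda^{-2})\,.
\]

Suppose that no $e_i$ has all its marks far from those of the other pairs. Then the tuple can be reordered so that at least $p/2$ of the pairs are not new. Such tuples contribute $O((U+1)^p\Lambda^{-p})=O((U+1)^pN^{-0.7})$.

Suppose now that some $e_i$ has all its marks far from the others. Average over the admissible positions $(x,y,x',y')$ of its four marks, for fixed $\sigma$. The unrestricted average of $W(\sigma;(x\,y),(x'\,y'))$ is $\overline W$. By~\eqref{eq:W}, the inadmissible positions carry $O(\Lambda^2/N)$ of this average, apart from those where $x'$ and $y'$ are close to each other. Apply Lemma~\ref{lm:rare}(ii) to the $W$-weighted law of $(x',y')$. It shows that the latter positions carry at most $N^{-0.8}$, outside an event of negligible probability. So the factor $w_b(e_i)-\overline W$ averages to $O(N^{-0.8})$. By the bound above for the other factors, these tuples contribute $O((U+1)^pN^{-0.8})$.

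Thus $\EE_\psi(S-\overline WU)^p=O((U+1)^pN^{-0.7})$, and
\[
\EE_\psi\big(|S-\overline WU|-\tfrac\epsilon2(U+1)\big)_+=O\big(\epsilon^{-p}N^{-0.7}(U+1)\big)=O\big(N^{-0.6}(U+1)\big)\,.
\]
By Lemma~\ref{lm:regular}, $|\overline W-1|\le\epsilon/2$ outside an event of negligible probability.
\end{proof}

\subsection{Merging all the components}
\begin{proof}[Proof of Proposition~\ref{pr:descent}]
For $b\in\cV$, let $r(b)$ be the number of components and $k(b)$ their least length. For $b\in\cV\setminus\cC$, let $J(b)$ be the set of pairs of darts on different components, at least one of which has length $k(b)$. Then $|J(b)|\ge2k(b)\big(2N-2k(b)\big)\ge2k(b)N$.

Let $\theta=1\pm5\epsilon$. Define $h$ on $\cV$, by downward induction on $r$, through
\[
h(b')=1+\theta\sum_{(b,e):\ e\in J(b),\ b^e=b'}\frac{h(b)}{|J(b)|}\,.
\]
This function is invariant under the centralizer of $\iota$, so it is constant on $\cC$. Put $Y(\theta)=\sum_{b\in\cV}\theta^{r(b)}$. Summing the recursion over all $b'$ with a given number of components, we find
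\begin{equation}\label{eq:h}
\theta\, h|_{\cC}=\frac{Y(\theta)}{|\cC|}\,,\qquad\sum_{b\in\cV}h(b)=\sum_{b\in\cV}\sum_{0\le j<r(b)}\theta^j\le\frac{Y(1+5\epsilon)}{5\epsilon}\,.
\end{equation}

A term of the recursion with $k(b)=j$ corresponds to a pair $e^*$ at distance $j$ in a cycle of $\iota b'$. There are at most $2N$ such pairs, and $K<j\le k(b')$. Induction therefore gives
\[
h(b')\le1+\theta\sum_{K<j\le k(b')}\frac1j\Big(\frac jK\Big)^{1+10\epsilon}\le\Big(\frac{k(b')}K\Big)^{1+10\epsilon}.
\]
In particular, $h(b)/|J(b)|=O(1/(KN))$.

Next we evaluate $Y$. There are $2^NN!\prod_k\big((2k)^{r_k}r_k!\big)^{-1}$ involutions $b$ with $r_k$ components of length $k$. Hence $Y(\theta)/|\cC|$ is $2N$ times the coefficient of $t^N$ in $(1-t)^{-\theta/2}B(t)$, where now $B(t)=\exp(-\frac\theta2\sum_{k\le K}t^k/k)$. The coefficients of $B$ satisfy $\sum_j|B_j|e^{j/K}=O(K^2)$. It follows that
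\begin{equation}\label{eq:Y}
\frac{Y(\theta)}{|\cC|}=\frac{2N^{\theta/2}}{\Gamma(\theta/2)}\big(B(1)+O(K^3/N)\big)=\frac{2\sqrt N}{\sqrt\pi}\,e^{-H}\big(1+O(\epsilon\log N)\big)\,.
\end{equation}

Put $V=|\Omega\cap\cV|$, $A=\sum_{b\in\Omega\cap\cV}h(b)$ and $A_1=\sum_{b\in\Omega\cap\cC}h(b)$. By~\eqref{eq:reversible},
\begin{equation}\label{eq:flux}
\sum_{b\in\Omega\cap\cV\setminus\cC}h(b)\sum_{e\in J(b)}\frac{w_b(e)}{|J(b)|}=\sum_{b'\in\Omega\cap\cV}\ \sum_{e'}\rho_{b'}(e')\,w_{b'}(e')\,.
\end{equation}
Here $\rho_{b'}(e')=h(b)/|J(b)|$ if $(b',e')=(b^e,e^*)$ with $b\in\cV\setminus\cC$ and $e\in J(b)$, and $\rho_{b'}(e')=0$ otherwise. Both inner sums have the form treated in Lemma~\ref{lm:spread}. On the left $U=1$, and on the right $U=(h(b')-1)/\theta$.

In~\eqref{eq:flux} the involution $a\in\cC$ is fixed, whereas in Lemma~\ref{lm:spread} it is random. Let $u(a,b)\ge0$ be invariant under the centralizer of $\iota$. Since this centralizer is transitive on $\cC$,
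\[
\sum_{b\in\Omega\cap\cV}u(a,b)\le\frac1{|\cC|}\sum_{b\in\cV}\ \sum_{a'\in\cI:\ \iota a'b\in\Sigma}u(a',b)\,.
\]
By~\eqref{eq:onesided}, the inner sum has $|\Omega(\iota b)|\le2|\Omega|$ terms. We apply this inequality to the excess $(|S-U|-\epsilon(U+1))_+$, multiplied by $h(b)$ for the left side of~\eqref{eq:flux}. It shows that the two sides of~\eqref{eq:flux} differ from $A-A_1$ and from $(A-V)/\theta$, respectively, by at most $2\epsilon A+\cE$, where
\[
\cE=O\Big(N^{-0.6}\,\frac{|\Omega|}{|\cC|}\sum_{b\in\cV}h(b)\Big)=O\big(N^{-0.09}e^{-H}|\Omega|\big)=O(N^{-0.09}V)\,.
\]
Here we used~\eqref{eq:h}, \eqref{eq:Y} and Proposition~\ref{pr:short}. Consequently,
\[
|\theta A_1-V-(\theta-1)A|\le5\epsilon A+3\cE\,.
\]
For $\theta=1+5\epsilon$ this gives $\theta A_1\ge V-3\cE$, and for $\theta=1-5\epsilon$ it gives $\theta A_1\le V+3\cE$. By~\eqref{eq:h}, $\theta A_1=|\Omega\cap\cC|\,Y(\theta)/|\cC|$. The proposition now follows from~\eqref{eq:Y}.
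\end{proof}

\section{Proofs of the main results}\label{s:proofs}

It remains to check that symmetric configurations do not affect the count.

\begin{Lemma}\label{lm:sym}
For every $u\in\mathrm{Dih}$ other than the identity, $\PP_\phi(ub=bu)=O(N^{-2})$.
\end{Lemma}
\begin{proof}
The permutation $u$ preserves $\phi$-distances, and either rotates the two cycles of $\phi$ or exchanges them. Replacing $u$ by a power, we may assume that it moves every dart by $\phi$-distance at least $N/3$. Call a set of darts separated if their mutual $\phi$-distances exceed $L$. The averaging argument behind~\eqref{eq:calibrate} shows that $j\le6$ prescribed arcs with separated ends occur with probability $O(N^{-j})$.

Suppose that $b$ commutes with $u$. If $x$ is not defective, then either $bx$ is within distance $L$ of $u^{\pm1}x$, or the ends of the arcs $\{x,bx\}$ and $\{ux,ubx\}$ are separated. By Lemma~\ref{lm:rare}(i), we may assume that one of these alternatives holds for at least $N/2$ darts. Then at least $const\cdot N^3$ triples of darts satisfy it with all the arcs involved separated. The expected number of such triples is $O((NL)^3N^{-3})$ for the first alternative, and $O(N^6N^{-6})$ for the second. Markov's inequality gives the bound $O(L^3/N^3)$.
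\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:arc}]
Recall that $1-q=d_\nu/N$ and $(2N-1)!!=2^NN!\,(\pi N)^{-1/2}(1+O(1/N))$. Formula~\eqref{eq:onesided} gives
\[
|\Omega_\nu(\phi)|=\frac{2^{N+1}N!}{\sqrt\pi\,z_\nu\sqrt{d_\nu}}\,\big(1+O(N^{-0.4})\big)\,.
\]
By Propositions~\ref{pr:descent} and~\ref{pr:short},
\[
|\Omega\cap\cC|=\sum_{\nu\in\cP}|\Omega_\nu(\phi)|\,\frac{\sqrt\pi}{2\sqrt{d_\nu}}\,\big(1+O(\epsilon\log N)\big)=2^NN!\sum_{\nu\in\cP}\frac1{z_\nu d_\nu}\,\big(1+O(g^{-c})\big)\,.
\]
In particular, $|\Omega\cap\cC|\ge|\Omega|/(2\sqrt N)$. By Burnside's lemma and Lemma~\ref{lm:sym}, the numbers of $\mathrm{Dih}$-orbits in $\Omega\cap\cC$ and in $\Omega$ are
\[
\frac{|\Omega\cap\cC|+O(|\Omega|/N)}{2N}\qquad\text{and}\qquad\frac{|\Omega|+O(|\Omega|/N)}{2N}\,.
\]
This proves Theorem~\ref{th:main} and the first statement of Theorem~\ref{th:arc}. The second statement is proved below.
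\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
Let $\xi_1,\dots,\xi_F$ be independent, with $\PP(\xi_i=j)=x^j/(j\Phi(x))$ for $j\ge2$. Their mean is $x^2/((1-x)\Phi(x))$, which increases from $2$ to $\infty$ as $x$ runs over $(0,1)$. So $x$ is well defined and stays in a compact subset of $(0,1)$. The mean equals $2N/F$, and the variance is $v$. By the local limit theorem,
\[
\sum_{\nu\in\cP_{g,0}(N)}\frac1{z_\nu}=\frac{\Phi(x)^F}{F!\,x^{2N}}\,\PP(\xi_1+\dots+\xi_F=2N)\sim\frac{\Phi(x)^F}{F!\,x^{2N}\sqrt{2\pi vF}}\,.
\]
Under the weights $1/z_\nu$, the number $m_2$ is distributed as the number of $\xi_i$ equal to $2$, conditioned on the value of the sum. Its unconditional mean is $(1-x)N$, and the conditioning event has probability of order $N^{-1/2}$. By Hoeffding's inequality, $d_\nu=xN+O(N^{2/3})$ outside a set of negligible relative weight.

We may therefore replace $d_\nu$ by $xN$ in Theorems~\ref{th:main} and~\ref{th:arc}. This gives the second statement of Theorem~\ref{th:arc}. The corollary follows from $\Phi(x)/\varphi=x^2/(2(1-x))$ and from Stirling's formula in the form $(N-1)!/F!\sim N^{2g-3}\varphi^{-F-1/2}e^{F-N}$.
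\end{proof}

\end{document}
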